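\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amsfonts,amssymb,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{qst}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\Confdim}{\operatorname{Confdim}}

\begin{document}
\title{$Out(F_r)$ Mapping Torus Rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Thurston's hyperbolization theorem, the mapping tori of all pseudo-Anosov homeomorphisms of closed surfaces have quasi-isometric fundamental groups. We show that the $Out(F_r)$ analog is false. The mapping tori of ageometric fully irreducible outer automorphisms fall into infinitely many quasi-isometry classes. Each class we construct is rigid, in the sense that any two finitely generated groups in it are commensurable, and no free group mapping torus from outside the class quasi-isometrically embeds in it.
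\end{abstract}

\maketitle

\section{Introduction}

An element $\phi$ of $Out(F_r)$, the outer automorphism group of the free group of rank $r$, determines a \emph{mapping torus} $G_\phi=F_r\rtimes_\phi\Z$. This paper concerns the large-scale geometry of $G_\phi$ when $\phi$ is fully irreducible. Fully irreducibles play the part that pseudo-Anosovs play in the mapping class group, and we ask whether they also share a single geometry.

We begin with the surface picture. A pseudo-Anosov has a list of singularity indices, whose sum is fixed by the Poincar\'e--Hopf formula. Masur and Smillie \cite{ms93} determined which lists occur. The coarse geometry of the mapping torus sees none of this. For a closed surface, Thurston's theorem makes the mapping torus a closed hyperbolic $3$-manifold, so its fundamental group is quasi-isometric to $\mathbb H^3$, whatever the genus and the singularities.

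For a fully irreducible, the Poincar\'e--Hopf formula weakens to the inequality $0>i(\phi)\ge 1-r$ of \cite{gjll}. The fully irreducibles for which it is strict are called \emph{ageometric}. Pfaff \cite{pfaff} showed that in rank $3$ they realize every index list allowed by the strict inequality, and Coulbois and Lustig \cite{cl15} proved this in all ranks. So fully irreducibles have a freedom that pseudo-Anosovs lack.

It has not been clear whether they have any more freedom geometrically. If $\phi$ is fully irreducible and not induced by a surface homeomorphism, then $G_\phi$ is word hyperbolic \cite{bf92,bri00}, as in the closed surface case. Its boundary is always the Menger curve \cite{kk00,ahs}, so the topology of the boundary distinguishes none of these groups. This leaves the following.

\begin{qst}\label{Q}
Are the mapping tori of all nongeometric fully irreducibles quasi-isometric to one another? Which groups are quasi-isometric to such a mapping torus?
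\end{qst}

We answer the first question, and we answer the second for an infinite family. Two groups are \emph{commensurable} if they have isomorphic subgroups of finite index.

\begin{thm}\label{T:intro}
There are ageometric fully irreducibles $\phi_k\in Out(F_{r_k})$, $k\ge3$, with the following properties.
\begin{enumerate}
\item For $k\ne l$, there is no quasi-isometric embedding of $G_{\phi_k}$ in $G_{\phi_l}$. In particular, these groups are pairwise not quasi-isometric.
\item Every finitely generated group quasi-isometric to $G_{\phi_k}$ is commensurable with it.
\item If $s\ge2$, $\psi\in Out(F_s)$, and $G_\psi$ quasi-isometrically embeds in $G_{\phi_k}$, then $\psi$ is fully irreducible and $G_\psi$ is commensurable with $G_{\phi_k}$.
\item $G_{\phi_k}$ has infinite index in its abstract commensurator.
\end{enumerate}
Moreover, for each $n$ there is a $d$ such that, for every $r>1$ with $r\equiv1\pmod d$, the ageometric fully irreducibles in $Out(F_r)$ give at least $n$ quasi-isometry classes of mapping tori.
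\end{thm}

By Margulis' criterion, property (4) is the one that singles out the arithmetic groups among hyperbolic $3$-manifold groups. The $\phi_k$ can therefore be regarded as arithmetic fully irreducibles. The geometry that replaces $\mathbb H^3$ for $\phi_k$ is a Fuchsian building, whose chambers are right-angled $2k$-gons and whose edges lie alternately in $2k$ and $2k-2$ chambers.

The proof is short because it rests on deep work of others. The geometry and rigidity of Fuchsian buildings are due to Bourdon \cite{bou00}, Bourdon--Pajot \cite{bp00}, Xie \cite{xie}, and Haglund \cite{hag06}. Fibrations come from Kielak's theorem \cite{kie}, as extended by Fisher \cite{fis}. We bring these to bear on $Out(F_r)$ by means of a criterion for full irreducibility that uses only the boundary of $G_\phi$ (Proposition \ref{P:FIC}). It applies to the lattices of every right-angled Fuchsian building of Euler characteristic zero. The criterion uses the loss of dimension on porous sets, in the way Carrasco and Mackay do in \cite{cm22}.

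The closest earlier results concern commensurability. Mutanguha \cite{mut} proved that being irreducible and atoroidal is a commensurability invariant of the mapping torus, and further invariants of this kind appear in \cite{depth}. In another direction, \cite{cdss} and \cite{imn} find infinitely many quasi-isometry classes of algebraically fibered hyperbolic groups, separating them by conformal dimension. That cannot be done here, since all our boundaries have conformal dimension $2$. We know of no earlier pair of nongeometric fully irreducibles whose mapping tori were shown not to be quasi-isometric.

The theorem has limits. The fibering theorem does not supply train track representatives, and we do not compute the ranks $r_k$ or the index lists of the $\phi_k$. We do not prove that infinitely many classes occur in one fixed rank. Nor do we prove that full irreducibility is a quasi-isometry invariant outside the classes constructed here.

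\section{Definitions and Background}\label{s:Dfs}

\noindent\textbf{Fully irreducibles and mapping tori.}

An element $\phi\in Out(F_r)$ is \emph{fully irreducible} if no nontrivial proper free factor has $\phi$-periodic conjugacy class. For a representative $\Phi\in Aut(F_r)$, we write
$$G_\phi=\langle F_r,t\mid t^{-1}xt=\Phi(x),\ x\in F_r\rangle .$$
Note that $G_{\phi^{-1}}\cong G_\phi$, and that $G_{\phi^j}$ has finite index in $G_\phi$ for $j\ge1$.

If $G_\phi$ is hyperbolic and $r\ge1$, then $\phi$ has no nontrivial periodic conjugacy class, since one would produce a subgroup $\Z^2$. In that case $r\ge3$ and $\phi$ is not induced by a surface homeomorphism. A nongeometric fully irreducible is \emph{ageometric} if $i(\phi)>1-r$ and \emph{parageometric} if $i(\phi)=1-r$; see \cite{hm11}. We need one fact about this distinction.

\begin{thm}[\cite{hm07,gui}]\label{T:para}
If $\phi$ is a nongeometric fully irreducible, then at least one of $\phi$ and $\phi^{-1}$ is ageometric.
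\end{thm}

\vskip10pt
\noindent\textbf{Conformal dimension and $\ell^2$-Betti numbers.}

Let $G$ be a nonelementary hyperbolic group. The \emph{conformal gauge} of $\partial G$ consists of the metrics quasisymmetric to a visual metric. A metric is \emph{Ahlfors $Q$-regular} if some Borel measure gives each ball of radius $\rho\le\operatorname{diam}\partial G$ a mass comparable to $\rho^Q$. The infimum of the $Q$ occurring in the gauge is the conformal dimension $\Confdim\partial G$. A quasi-isometric embedding of hyperbolic groups induces a quasisymmetric embedding of boundaries.

A set $Y\subset\partial G$ is \emph{porous} if, for some $c>0$, each ball $B(y,\rho)$ with $y\in Y$ and $\rho\le\operatorname{diam}\partial G$ contains a ball of radius $c\rho$ disjoint from $Y$. Since $\partial G$ is uniformly perfect, porosity does not depend on the choice of metric in the gauge.

We write $b_j^{(2)}$ for $\ell^2$-Betti numbers, for which \cite{luck} is our reference. We use the following facts.

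\begin{enumerate}[label=(F\arabic*)]
\item A porous subset of an Ahlfors $Q$-regular space has Assouad dimension less than $Q$ \cite[Lemma 3.12]{bhr}.
\item $\Confdim\partial G$ is at most the Assouad dimension of any metric in the gauge \cite[Theorem 14.16]{hei}.
\item If $\Confdim\partial G<2$, then $b_1^{(2)}(G)>0$. Indeed, the first $\ell^p$-cohomology of $G$ is nonzero for $p>\Confdim\partial G$ \cite{bp03}, and it is reduced because $G$ is nonamenable.
\item $b_1^{(2)}(G_\psi)=0$ for every outer automorphism $\psi$ of a finitely generated free group \cite[Theorem 1.39]{luck}.
\end{enumerate}

\vskip10pt
\noindent\textbf{Right-angled Fuchsian buildings.}

Fix $p\ge5$ and integers $\m=(m_1,\dots,m_p)$, all at least $3$, with indices read modulo $p$. Set
$$\Lambda(\m)=\langle s_1,\dots,s_p\mid s_i^{m_i}=1,\ [s_i,s_{i+1}]=1\rangle .$$
The building $\Delta(\m)$ has one \emph{chamber} for each $g\in\Lambda(\m)$. Each chamber is a copy of a regular right-angled hyperbolic $p$-gon with sides numbered cyclically. The $m_i$ chambers in a coset $g\langle s_i\rangle$ are glued along their $i$-th sides. The result is a CAT$(-1)$ complex on which $\Lambda(\m)$ acts properly and cocompactly, so $\Lambda(\m)$ is hyperbolic. Its Euler characteristic is
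$$\chi(\m)=1-\sum_{i=1}^p\frac1{m_i}+\sum_{i=1}^p\frac1{m_im_{i+1}} .$$
Cutting each chamber into $p$ squares turns $\Delta(\m)$ into a CAT$(0)$ square complex.

Let $W$ be the Coxeter group obtained by replacing every $m_i$ by $2$, and call its generators $\sigma_1,\dots,\sigma_p$. For $w\in W$ with reduced expression $\sigma_{i_1}\cdots\sigma_{i_n}$, put
$$q_w=(m_{i_1}-1)\cdots(m_{i_n}-1).$$
The weighted growth exponent of $W$ is
$$\tau(\m)=\inf\Big\{s>0:\sum_{w\in W}q_w^{-s}<\infty\Big\}.$$

\begin{thm}[\cite{bou00,bp00}]\label{T:B}
The conformal gauge of $\partial\Lambda(\m)$ contains an Ahlfors regular metric of dimension $1+1/\tau(\m)$.
\end{thm}

\begin{thm}[\cite{bp00,xie}]\label{T:BP}
Every quasi-isometry $\Delta(\m)\to\Delta(\m')$ lies at finite distance from an isomorphism of complexes. Consequently, every finitely generated group quasi-isometric to $\Delta(\m)$ acts on it properly and cocompactly by automorphisms.
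\end{thm}

\begin{thm}[\cite{hag06}]\label{T:H}
If $p\ge6$, then any two uniform lattices in $Aut(\Delta(\m))$ are commensurable.
\end{thm}

\begin{thm}[\cite{hag08,kt}]\label{T:KT}
The group $Aut(\Delta(\m))$ is not discrete, and the commensurator of $\Lambda(\m)$ is dense in it.
\end{thm}

\vskip10pt
\noindent\textbf{Virtual fibering.}

A hyperbolic group acting properly and cocompactly on a CAT$(0)$ cube complex is virtually special \cite{ago13}. It is therefore virtually torsion-free, and it virtually satisfies Agol's RFRS condition \cite{ago08}. We use that condition only as the hypothesis of the next theorem.

\begin{thm}[\cite{kie,fis}]\label{T:KF}
Let $G$ be a virtually RFRS group of type $FP_n(\Q)$, with $b_j^{(2)}(G)=0$ for all $j\le n$. Then a finite-index subgroup of $G$ maps onto $\Z$ with kernel of type $FP_n(\Q)$.
\end{thm}

\section{Verification Criteria}\label{s:crit}

We must recognize a building lattice as a mapping torus, and then show that the monodromy is fully irreducible without knowing it explicitly. This section gives the criteria for doing so.

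\vskip10pt
\noindent\textbf{Finding porous limit sets.}

\begin{lem}\label{L:holes}
Let $G$ and $H$ be nonelementary hyperbolic groups, and let $f\colon H\to G$ be a quasi-isometric embedding with limit set $Y\subset\partial G$. Then either $Y$ is porous or, for some $D$, the $D$-neighborhood of $f(H)$ contains balls of arbitrarily large radius.
\end{lem}

\begin{proof}
After a translation, we may assume $1\in f(H)$. Give $\partial G$ a visual metric $\varrho$ of parameter $\epsilon$. All rays below are geodesic rays from $1$. There is a constant $C\ge\max(1,\operatorname{diam}\partial G)$ with the following three standard properties.
\begin{enumerate}[label=(\roman*)]
\item Each ray to a point of $Y$ stays within $C$ of $f(H)$.
\item For each $x\in G$ there is a ball $B_x\subset\partial G$ of radius $C^{-1}e^{-\epsilon|x|}$ such that each ray to a point of $B_x$ passes within $C$ of $x$.
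\item If rays to $z$ and $z'$ both pass within $s$ of $x$, then $\varrho(z,z')\le Ce^{\epsilon(s-|x|)}$.
\end{enumerate}

Suppose the second alternative fails for $D=2C$. Then there is an $R$ such that every ball of radius $R$ in $G$ contains a point farther than $2C$ from $f(H)$.

Take $y\in Y$ and $0<\rho\le\operatorname{diam}\partial G$. On a ray to $y$, let $x$ be the first vertex with $Ce^{\epsilon(R+C-|x|)}<\rho$. Then $x\neq1$, so $e^{-\epsilon|x|}$ is comparable to $\rho$, with constants independent of $y$ and $\rho$. Choose $x'$ within $R$ of $x$ and farther than $2C$ from $f(H)$.

By (i) and (ii), the ball $B_{x'}$ is disjoint from $Y$. By (ii) and (iii), it is contained in $B(y,\rho)$. Its radius is at least $C^{-1}e^{-\epsilon R}e^{-\epsilon|x|}$, which is at least a fixed multiple of $\rho$. Thus $Y$ is porous.
\end{proof}

\begin{prop}\label{P:embed}
Let $G$ be a nonelementary hyperbolic group whose conformal gauge contains an Ahlfors regular metric of dimension at most $2$. Let $H$ be a finitely generated group, not virtually cyclic, with $b_1^{(2)}(H)=0$. If there is a quasi-isometric embedding $f\colon H\to G$, then $H$ is quasi-isometric to $G$. If $f$ is the inclusion of a subgroup, then $H$ has finite index in $G$.
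\end{prop}

\begin{proof}
The group $H$ is nonelementary hyperbolic. Suppose the limit set $Y$ of $f(H)$ were porous. By (F1), it would have Assouad dimension less than $2$ in the given regular metric. Since $Y$ is quasisymmetric to $\partial H$, (F2) would give $\Confdim\partial H<2$. This contradicts (F3).

By Lemma \ref{L:holes}, there are therefore a constant $D$ and points $g_n\in G$ such that $B(g_n,n)$ lies in the $D$-neighborhood of $f(H)$. Choose $h_n\in H$ with $d(f(h_n),g_n)\le D$, and put
$$f_n(h)=g_n^{-1}f(h_nh).$$
The $f_n$ are quasi-isometric embeddings with common constants, and $|f_n(1)|\le D$. As $G$ is locally finite, a subsequence converges pointwise to a quasi-isometric embedding $f_\infty$.

Fix $x\in G$. For $n\ge|x|$ there is a $u_n\in H$ with $d(f_n(u_n),x)\le D$. The lengths $|u_n|$ are bounded independently of $n$. So one value $u$ occurs infinitely often along our subsequence, and $d(f_\infty(u),x)\le D$. Hence $f_\infty$ is a quasi-isometry.

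Now let $f$ be the inclusion of a subgroup. In the Schreier graph on $H\backslash G$, the ball of radius $n$ about $Hg_n$ lies in the ball of radius $D$ about $H$. Its cardinality is therefore bounded independently of $n$. In an infinite connected graph, a ball of radius $n$ has at least $n+1$ vertices. So $H\backslash G$ is finite.
\end{proof}

\vskip10pt
\noindent\textbf{A full irreducibility criterion.}

The next lemma is a case of Mitra's retraction \cite{mit}. We include its short proof.

\begin{lem}\label{L:retract}
If $\Phi\in Aut(F_r)$ satisfies $\Phi(A)=A$ for a free factor $A$, then $H=\langle A,t\rangle\cong A\rtimes\Z$ is quasi-isometrically embedded in $G_\phi$.
\end{lem}

\begin{proof}
Extend a basis of $A$ to a basis of $F_r$. For $x\in F_r$, let $\pi(x)$ be the longest initial segment of the reduced word $x$ that lies in $A$. Then $\pi(ax)=a\pi(x)$ for $a\in A$. Define
$$P\colon G_\phi\to H,\qquad P(t^nx)=t^n\pi(x).$$
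This map is the identity on $H$, so it suffices to show that it is Lipschitz for the word metrics of $G_\phi$ and $H$.

Multiplying $t^nx$ on the right by a basis element of $F_r$ moves its image a distance at most $1$. To treat multiplication by $t$, write $x=\pi(x)y$, so that $\pi(y)=1$, and put $b=\pi(\Phi(y))$. Since $t^nxt=t^{n+1}\Phi(x)$, we have
$$P(t^nxt)=t^{n+1}\Phi(\pi(x))\,b=P(t^nx)\,t\,b .$$

It remains to bound the length of $b$. Write $\Phi(y)=bz$ as a reduced product. By bounded cancellation \cite{coo}, at most $C$ letters of $\Phi^{-1}(b)$ cancel in the product $y=\Phi^{-1}(b)\Phi^{-1}(z)$, where $C$ depends only on $\Phi$. The word $\Phi^{-1}(b)$ lies in $A$, while $\pi(y)=1$. So all of $\Phi^{-1}(b)$ cancels, and $|\Phi^{-1}(b)|\le C$. This bounds $|b|$.
\end{proof}

\begin{prop}\label{P:FIC}
Let $\phi\in Out(F_r)$ with $r\ge1$. Suppose that $G_\phi$ is hyperbolic and that its conformal gauge contains an Ahlfors regular metric of dimension at most $2$. Then $\phi$ is a nongeometric fully irreducible.
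\end{prop}

\begin{proof}
Suppose that $\phi^j$ fixes the conjugacy class of a nontrivial proper free factor $A$, for some $j\ge1$. The hypothesis passes to the finite-index subgroup $G_{\phi^j}$. We may thus assume that $j=1$, and choose the representative $\Phi$ so that $\Phi(A)=A$.

The subgroup $H=A\rtimes\Z$ is not virtually cyclic. It is quasi-isometrically embedded by Lemma \ref{L:retract}, and $b_1^{(2)}(H)=0$ by (F4). By Proposition \ref{P:embed}, it has finite index in $G_\phi$. But its index equals that of $A$ in $F_r$, which is infinite. So $\phi$ is fully irreducible. It is nongeometric because $G_\phi$ is hyperbolic.
\end{proof}

\vskip10pt
\noindent\textbf{Computing $\ell^2$-Betti numbers.}

The vanishing statement below is a case of the weighted $\ell^2$-cohomology computations of Davis, Dymara, Januszkiewicz, and Okun \cite{ddjo}. We give a direct argument, since the same series controls the dimension of the boundary.

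\begin{lem}\label{L:betti}
If $\chi(\m)=0$, then $\tau(\m)\ge1$ and all $\ell^2$-Betti numbers of $\Lambda(\m)$ vanish.
\end{lem}

\begin{proof}
We first show that the series $S=\sum_{w\in W}q_w^{-1}$ diverges. Suppose it converges. Call $T\subset\{1,\dots,p\}$ a \emph{clique} if it is empty, a singleton, or a consecutive pair. For $w\in W$, the set $Des(w)=\{i:|w\sigma_i|<|w|\}$ is a clique, and it is empty only when $w=1$.

Fix a clique $T$, and put $t_i=1/(m_i-1)$. Each left coset of $\langle\sigma_i:i\in T\rangle$ has a unique shortest element $u$, and contributes $q_u^{-1}\prod_{i\in T}(1+t_i)$ to $S$. Exactly one element $w$ of the coset has $Des(w)\supset T$, and it contributes $q_u^{-1}\prod_{i\in T}t_i$. Since $t_i/(1+t_i)=1/m_i$, we obtain
$$\sum_{w:\,Des(w)\supset T}q_w^{-1}=S\prod_{i\in T}\frac1{m_i}.$$
Multiply by $(-1)^{|T|}$ and sum over all cliques. On the left only the term $w=1$ survives, so $1=S\chi(\m)$. This contradicts $\chi(\m)=0$. Hence $S=\infty$, and in particular $\tau(\m)\ge1$.

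Next, let $c$ be a square-summable $2$-cycle on $\Delta(\m)$. Orient the chambers by the numbering of their sides, and regard $c$ as a function on $\Lambda(\m)$. The cycle condition says that $c$ sums to zero over each coset $g\langle s_i\rangle$.

For $w\in W$ with reduced expression $\sigma_{i_1}\cdots\sigma_{i_n}$, let
$$\Lambda_w=\{s_{i_1}^{a_1}\cdots s_{i_n}^{a_n}:0<a_j<m_{i_j}\}.$$
By the normal form theorem for graph products \cite{gre}, these sets partition $\Lambda(\m)$, and $|\Lambda_w|=q_w$. If $|w\sigma_i|>|w|$, then $\Lambda_w\cup\Lambda_{w\sigma_i}$ is the disjoint union of the cosets $g\langle s_i\rangle$ with $g\in\Lambda_w$. Induction on $|w|$ now gives
$$\sum_{g\in\Lambda_w}c(g)=(-1)^{|w|}c(1).$$
Applying the Cauchy--Schwarz inequality on each $\Lambda_w$ yields $\|c\|_2^2\ge|c(1)|^2S$. As $S=\infty$, we have $c(1)=0$. The same holds for every translate of $c$, so $c=0$.

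Thus $b_2^{(2)}(\Lambda(\m))=0$. The higher $\ell^2$-Betti numbers vanish because $\Delta(\m)$ is $2$-dimensional, and $b_0^{(2)}$ vanishes because the group is infinite. The alternating sum of all of them is $\chi(\m)=0$, so $b_1^{(2)}(\Lambda(\m))=0$ as well.
\end{proof}

\begin{ex}\label{E}
Let $p=2k$ with $k\ge3$, and let the entries of $\m$ alternate between $a$ and $b$. Then
$$\chi(\m)=1-\frac ka-\frac kb+\frac{2k}{ab},$$
which vanishes exactly when $(a-k)(b-k)=k(k-2)$. In particular, $\chi(\m_k)=0$ for
$$\m_k=(2k,\,2k-2,\,\dots,\,2k,\,2k-2).$$
The first case is the building of right-angled hexagons whose edges lie alternately in $6$ and $4$ chambers.

For any $\m$ with $\chi(\m)=0$, Theorem \ref{T:B} and Lemma \ref{L:betti} give an Ahlfors regular metric of dimension at most $2$ in the gauge of $\partial\Lambda(\m)$. By (F3) and Lemma \ref{L:betti}, the conformal dimension is at least $2$. So it equals $2$, and it is attained.
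\end{ex}

\section{Main Theorem}

We prove the following more precise statement, and then deduce Theorem \ref{T:intro}.

\begin{thm}\label{T:main}
Let $\m=(m_1,\dots,m_p)$, with $p\ge6$, all $m_i\ge3$, and $\chi(\m)=0$. There is an integer $d(\m)$ such that, for every $r>1$ with $r\equiv1\pmod{d(\m)}$, some ageometric fully irreducible $\phi\in Out(F_r)$ has mapping torus isomorphic to a finite-index subgroup of $\Lambda(\m)$. Each such $\phi$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item Every finitely generated group quasi-isometric to $G_\phi$ is commensurable with $G_\phi$.
\item If $s\ge2$, $\psi\in Out(F_s)$, and $G_\psi$ quasi-isometrically embeds in $G_\phi$, then $\psi$ is a nongeometric fully irreducible and $G_\psi$ is commensurable with $G_\phi$.
\item If $\phi'$ arises in the same way from $\m'$, then $G_{\phi'}$ quasi-isometrically embeds in $G_\phi$ if and only if $\m'$ is obtained from $\m$ by a rotation or reflection of the indices.
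\item $G_\phi$ has infinite index in its abstract commensurator.
\end{enumerate}
\end{thm}

\begin{proof}
Write $\Lambda=\Lambda(\m)$ and $\Delta=\Delta(\m)$. By Example \ref{E}, the conformal gauge of $\partial\Lambda$ contains an Ahlfors $2$-regular metric. The same is then true for every group quasi-isometric to $\Lambda$.

\vskip10pt
\noindent FIBERING:

The group $\Lambda$ is hyperbolic and acts properly and cocompactly on a CAT$(0)$ square complex, so it is virtually torsion-free and virtually RFRS. A torsion-free subgroup of finite index acts freely and cocompactly on the contractible $2$-complex $\Delta$. Its $\ell^2$-Betti numbers vanish by Lemma \ref{L:betti}. Theorem \ref{T:KF} therefore provides a torsion-free subgroup $G$ of finite index in $\Lambda$ and an exact sequence
$$1\to N\to G\to\Z\to1$$
with $N$ of type $FP_2(\Q)$.

Since $cd_\Q(N)\le cd_\Q(G)\le2$, the group $N$ is of type $FP(\Q)$. Fel'dman's theorem \cite[Theorem 5.5]{bie} then gives $cd_\Q(G)=cd_\Q(N)+1$, so $cd_\Q(N)\le1$. A finitely generated torsion-free group of rational cohomological dimension at most $1$ is free \cite{dun}. Hence $N\cong F_{r_0}$ and $G\cong G_{\phi_0}$ for some $\phi_0\in Out(F_{r_0})$. As $G$ is nonelementary hyperbolic, $r_0\ge3$.

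Put $d(\m)=r_0-1$, and let $r=1+nd(\m)$ with $n\ge1$. Choose a subgroup $N'$ of index $n$ in $N$. It is free of rank $r$. There are only finitely many subgroups of index $n$ in $N$, so some positive power $t^j$ of the stable letter normalizes $N'$. Then $\langle N',t^j\rangle$ has finite index in $\Lambda$, and it is the mapping torus of some $\phi\in Out(F_r)$.

\vskip10pt
\noindent FULL IRREDUCIBILITY:

Proposition \ref{P:FIC} shows that $\phi$ is a nongeometric fully irreducible. By Theorem \ref{T:para}, we may replace $\phi$ by its inverse if necessary and assume that it is ageometric. This does not change the group $G_\phi$.

\vskip10pt
\noindent PROPERTY (a):

Let $\Gamma$ be a finitely generated group quasi-isometric to $G_\phi$, and hence to $\Delta$. By Theorem \ref{T:BP}, it acts properly and cocompactly on $\Delta$ by automorphisms. The action preserves the subdivision into squares, so $\Gamma$ has a torsion-free subgroup $\Gamma_0$ of finite index. The kernel of the action is finite, so $\Gamma_0$ embeds in $Aut(\Delta)$ as a uniform lattice. By Theorem \ref{T:H}, it is commensurable with $\Lambda$, and therefore with $G_\phi$.

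\vskip10pt
\noindent PROPERTY (b):

The group $G_\psi$ is not virtually cyclic, and $b_1^{(2)}(G_\psi)=0$ by (F4). Proposition \ref{P:embed} shows that it is quasi-isometric to $G_\phi$. It is then commensurable with $G_\phi$ by (a), and Proposition \ref{P:FIC} shows that $\psi$ is a nongeometric fully irreducible.

\vskip10pt
\noindent PROPERTY (c):

If $G_{\phi'}$ quasi-isometrically embeds in $G_\phi$, then (b) makes $\Delta(\m')$ quasi-isometric to $\Delta(\m)$. By Theorem \ref{T:BP}, the two complexes are isomorphic. An isomorphism takes a chamber to a chamber and preserves the number of chambers containing each edge. Reading these numbers around a chamber recovers $\m$ up to rotation and reflection. Conversely, a rotation or reflection of the indices induces an isomorphism $\Lambda(\m')\cong\Lambda(\m)$.

\vskip10pt
\noindent PROPERTY (d):

The groups $G_\phi$ and $\Lambda$ have the same commensurator $\mathcal C$ in $Aut(\Delta)$. If $G_\phi$ had finite index in $\mathcal C$, then $\mathcal C$ would be discrete, hence closed, contrary to Theorem \ref{T:KT}. So the index is infinite.

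It remains to see that $\mathcal C$ injects into the abstract commensurator. An element of the kernel centralizes a uniform lattice, so it moves every point of $\Delta$ a bounded distance. It then fixes $\partial\Delta$ pointwise, and hence preserves every bi-infinite geodesic. Having two geodesics through each point that meet only at that point, we conclude that it is the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:intro}]
Apply Theorem \ref{T:main} to the tuples $\m_k$ of Example \ref{E}, and let $\phi_k$ be any of the resulting outer automorphisms. The tuple $\m_k$ has length $2k$, so (1) follows from (c). Statements (2), (3), and (4) are (a), (b), and (d). For the last assertion, take $d=d(\m_3)\,d(\m_4)\cdots d(\m_{n+2})$. Each of the tuples $\m_3,\dots,\m_{n+2}$ then yields an ageometric fully irreducible in every rank $r>1$ with $r\equiv1\pmod d$, and by (c) the $n$ mapping tori are pairwise not quasi-isometric.
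\end{proof}

\end{document}
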